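\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\II}{\mathrm{II}}

\title{Genuine $G_2$ and $Spin(7)$ metrics\\ near the iterated collapsing limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every weighted maximal submanifold over a compact base with boundary, with smooth K3 fibres, is the adiabatic limit of genuine torsion free $G_2$ or $Spin(7)$-structures. In particular, the formal power series solutions of Li and of Donaldson are asymptotic expansions of true solutions.
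\end{abstract}

\section{Introduction}

Our aim is to turn a formal collapsing mechanism for $G_2$-metrics into an existence theorem. The geometry is a circle bundle over a K3 fibration over a surface, where the circle, the K3 fibres and the base have sizes $t^2$, $t$ and $1$. Li \cite{Li} encoded the limit $t\to0$ by a weighted maximal submanifold of $H^2(K3)$, and proved that it generates a formal power series solution when the fibres are smooth. We show that it generates genuine torsion free $G_2$-structures over the whole base, asymptotic to that series (Theorems \ref{main} and \ref{asymptotic}). There is no condition on the topology of the base, the monodromy, the size of the data or the convexity of the boundary. The result relates to earlier work as follows.

\begin{itemize}
\item It also applies to Donaldson's adiabatic coassociative K3 fibrations over a 3-manifold with boundary. Donaldson constructed formal solutions over a ball \cite[Proposition 3]{Donaldson}. The absence of an existence theorem is pointed out in \cite{LiMukai}, and the perturbation to a true solution is still described as a hope in \cite[Remark 3]{LiGraphs}.

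\item To our knowledge, exact solutions of these types were previously obtained only under further symmetry, as in \cite{AS,Fowdar}, or by reduction to Calabi-Yau metrics, as in \cite{LiCY,SunZhang}. For flat torus fibres the adiabatic ansatz is already exact \cite{Baraglia}. When only the circle collapses, over an asymptotically conical base, Foscolo-Haskins-Nordstr\"om \cite{FHN} obtain a convergent series.

\item Our linear theory builds on Hitchin's analysis of the volume functional \cite{Hitchin} and on Donaldson's boundary value problem \cite{DonaldsonBVP}. That problem is Fredholm, but can be obstructed. We need to remove the obstructions, with bounds uniform in $t$.
\end{itemize}

The guiding idea is to estimate the variation of the 3-form itself, rather than a potential. The $L^2$ estimate is then scale invariant. A sequence violating it either has a nonzero weak limit, which the second variation of the weighted area excludes, or converges weakly to zero, which the product model $K3\times T^3$ excludes. Higher derivatives are controlled by Lie derivatives along vector fields preserving the fibration. The estimates are strong enough to start from the leading order ansatz, so existence does not rely on the formal solutions.

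We work entirely in the region of smooth fibres. Lefschetz singularities, walls and compact examples are not treated, and we do not claim that the formal series converge.

In the $Spin(7)$ setting, \cite{Li} gives only a leading order ansatz. We perturb it to an exact solution by a separate and shorter argument. In all three settings a simple condition on the second fundamental form guarantees full holonomy.

\section{Local differential geometry}

\subsection{Adiabatic data}

Let $B$ be a compact connected oriented $n$-manifold with nonempty boundary, and let $\pi:N\to B$ be a smooth bundle with fibre the K3 manifold $X$. The cohomology groups of the fibres form flat bundles $\cH^q$. A dot denotes the intersection form, and $\mu\in\cH^4$ has integral one. We consider three settings.
\begin{itemize}
\item[(I)] $n=2$ and $M\to N$ is a principal circle bundle \cite[section 2.3]{Li}.
\item[(II)] $n=3$ and $M=N$ \cite{Donaldson}.
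\item[(III)] $n=3$ and $M\to N$ is a principal circle bundle \cite[section 5.3]{Li}.
\end{itemize}
Fix a connection $\vartheta$ on the circle bundle, and let $e$ be the flat section of $\cH^2$ defined by $d\vartheta$. All tensors on $M$ are circle invariant. In (II) we omit $\vartheta$, and put $e=0$ and $h=1$ below.

A \textbf{positive section} consists of a closed 1-form $\xi\in\Omega^1(B,\cH^2)$ such that $\tilde g=\xi\cdot\xi$ is Riemannian, and a function $h>0$ with $dh=2e\cdot\xi$. Locally $\xi=dH$ for a spacelike immersion $H$ into $H^2(X)$. In (I) we also fix a flat section $p$ of $\cH^2$ with $p\cdot p=1$, $p\cdot e=0$ and $p\cdot\xi=0$. All data are smooth up to the boundary. Writing $\star$ and $\vol$ for the Hodge star and volume form of $\tilde g$, the \textbf{weighted maximal submanifold equation} is
\begin{equation}\label{wms}
d(h^{1/2}\star\xi)=h^{-1/2}e\,\vol .
\end{equation}

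Choose a horizontal distribution on $N$. The tangent bundle of $M$ descends to a bundle $V\oplus W$ on $N$, where $V$ is tangent to the K3 fibres, and $W$ is the pullback of $TB\oplus\R\partial_\vartheta$. Define a local coframe $\theta^i$ and classes $[\omega_i]$ as follows.
\begin{itemize}
\item In (II) and (III), $\theta^1,\theta^2,\theta^3$ is an oriented orthonormal coframe on $B$, and $\sum\theta^i[\omega_i]=h^{1/2}\xi$.
\item In (I), $\theta^2,\theta^3$ is such a coframe, $\theta^1=h^{-1/2}\vartheta$, $[\omega_1]=-h^{1/2}p$, and $\theta^2[\omega_2]+\theta^3[\omega_3]=h^{1/2}\star\xi$.
\end{itemize}
We assume that the fibres carry a smooth family of hyperk\"ahler metrics whose standard triples $\omega_i$ have these classes. This is the standing hypothesis of \cite{Donaldson,Li}: starting from a map $H$, the Torelli theorem supplies such a bundle, for a suitable orientation of $B$, exactly when $H$ avoids excess $(-2)$-classes. Put
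\[
\phi_0=\theta^{123}-\sum\theta^i\wedge\omega_i,\qquad
\psi_0=\vol_X-\sum_{\rm cyc}\theta^{jk}\wedge\omega_i .
\]
The \textbf{adiabatic structure} $\varphi_0$ is the $G_2$ form $\phi_0$ in (I) and (II), and the $Spin(7)$ form $\Phi_0=h^{-1/2}\vartheta\wedge\phi_0+\psi_0$ in (III).

\subsection{Rescaled forms and the main theorems}

Give weight $0$ to $T^*B$, weight $1$ to $V^*$ and weight $2$ to $\vartheta$. Let $\delta_t$ multiply forms of weight $k$ by $t^k$. Then $\delta_t\varphi_0$ is the leading order ansatz of \cite{Li,Donaldson}, with $\epsilon=t^2$. We always represent the form $\delta_t\alpha$ by $\alpha$. Algebraic constructions, such as $\Theta(\phi)=*_\phi\phi$, are unchanged, while the exterior derivative becomes
\[
d_t=\delta_t^{-1}d\,\delta_t=t^{-1}d_f+D+tD_1+t^2D_2,\qquad D=d_H+\kappa\wedge i_{\partial_\vartheta}.
\]
Here $d_f$ and $d_H$ are the fibrewise and horizontal derivatives, $\kappa$ is the vertical part of $d\vartheta$, and $D_1,D_2$ are algebraic.

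For a tensor, $O(t^m)$ means that each $C^k$ norm on $N$, taken with respect to fixed metrics, is at most $C_kt^m$ for $t<t_k$. A change of $\vartheta$ or of the horizontal distribution modifies forms by terms of lower weight. It therefore acts on rescaled forms by an automorphism $1+O(t)$.

\begin{thm}\label{main}
In each of the settings (I), (II), (III), the following are equivalent.
\begin{itemize}
\item[(a)] The positive section satisfies (\ref{wms}).
\item[(b)] For all small $t$ there is an invariant torsion free structure $\delta_t\varphi_t$ on $M$, with $\varphi_t\to\varphi_0$ uniformly as $t\to0$.
\end{itemize}
If they hold, $\varphi_t$ can be chosen smooth in the interior and $C^1$ up to the boundary, with $\sup_M|\varphi_t-\varphi_0|\le Ct^{1/2}$, and with $\varphi_t=\varphi_0+O(t)$ over compact subsets of the interior. In (III), smoothness and the $O(t)$ estimate hold up to the boundary.
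\end{thm}

In (I) these structures are exact solutions of the Apostolov-Salamon equation. A \textbf{formal solution} in (I) or (II) is a series $\hat\phi=\phi_0+t\hat\phi_1+t^2\hat\phi_2+\ldots$, with coefficients smooth on $N$, satisfying $d_t\hat\phi=0$ and $d_t\Theta(\hat\phi)=0$. After rescaling, the series of \cite[section 3]{Li} and \cite[Proposition 3]{Donaldson} have this form.

\begin{thm}\label{asymptotic}
Given any formal solution, the structures in Theorem \ref{main} can be chosen so that
$\varphi_t-\phi_0-\sum_{j=1}^mt^j\hat\phi_j=O(t^{m+1})$ on all of $M$, for every $m$.
\end{thm}

\subsection{The cohomological complex}

Let $\cC^*$ be the space of smooth forms which are harmonic along the fibres, and let $\Pi$ be the fibrewise harmonic projection. A subscript $c$ means compact support in the interior. We identify $\cC^*$ with $\Omega^*(B,\cH^*)\oplus\vartheta\wedge\Omega^*(B,\cH^*)$. Then $d_0=\Pi D$ is the de Rham differential of the flat bundles, extended by $d_0\vartheta=e$. In this notation
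\begin{equation}\label{classes}
\begin{aligned}
\text{(I)}\quad&\phi_0=\vartheta\wedge(h^{-1/2}\vol+p)-h^{1/2}\star\xi,\\
&\psi_0=-\vartheta\wedge\xi+h^{1/2}p\,\vol+\tfrac12h\mu,\\
\text{(II)}\quad&\phi_0=\vol-\xi,\qquad\psi_0=\tfrac12\mu-\star\xi,\\
\text{(III)}\quad&\Phi_0=\vartheta\wedge(h^{-1/2}\vol-\xi)+\tfrac12h\mu-h^{1/2}\star\xi .
\end{aligned}
\end{equation}
Thus (\ref{wms}) is equivalent to $d_0\phi_0=d_0\psi_0=0$ in (I) and (II), and to $d_0\Phi_0=0$ in (III). The next lemma is an elementary instance of the link between adiabatic limits and the Leray spectral sequence (\emph{cf.} \cite{MM}).

\begin{lem}\label{lift}
Let $a\in\cC^*$.
\begin{enumerate}
\item There is a form $\iota_ta=a+O(t)$, with the same support in $B$, such that $d_t\iota_ta=d_0a+O(t)$.
\item Suppose $d_0a=0$, and in (III) that $a$ has degree four. Then there is $a_t=a+O(t)$ with $d_ta_t=0$.
\end{enumerate}
\end{lem}

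\begin{proof}
Since $d_fD+Dd_f=0$, the form $Da$ is fibrewise closed. Fibrewise Hodge theory gives $Da=d_0a+d_fb$, and we take $\iota_ta=a-tb$.

For part 2 we use the following observation. Let $\beta$ be a closed form on $N$ whose components have horizontal degree at least $s\ge n-2$. Suppose that the component of horizontal degree $s$ has even vertical degree, and has fibre class $db$ with $b\in\Omega^{s-1}(B,\cH^*)$. Then $\beta=d\tilde b$, where $\tilde b$ is the harmonic representative of $b$ plus terms of higher horizontal degree.

Indeed, after subtracting the derivative of that representative, the component of degree $s$ is fibrewise exact, and we remove it by a fibrewise primitive. The component of degree $s+1$ is then fibrewise closed of odd vertical degree, so it can be removed as well. What remains has horizontal degree at least $n$. It can be removed because $H^n(B,\cH^*)=0$.

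We may assume $a=\vartheta\wedge a'+a''$ has pure weight $k$, so that $da'=0$ and $da''=-ea'$. Apply the observation with $\beta=0$, $b=a'$, and then with $\beta=-d\vartheta\wedge\tilde a'$, $b=a''$. The condition on $s$ holds in the second step of (III), since $a'$ has odd horizontal degree. If $a'=0$, just use $\beta=0$, $b=a''$. We obtain a closed form $\tilde a=\vartheta\wedge\tilde a'+\tilde a''$, equal to $a$ plus terms of lower weight. Take $a_t=t^k\delta_t^{-1}\tilde a$.
\end{proof}

This already proves (b)$\Rightarrow$(a) in Theorem \ref{main}. We pair the closed forms $\varphi_t$, and $\Theta(\varphi_t)$ in the $G_2$ case, with $d_t\iota_ta$ for $a\in\cC^*_c$, and let $t\to0$. From now on we assume (\ref{wms}).

\section{Uniform linear theory}\label{linear}

In this section we are in setting (I) or (II). Fix any $d_t$-closed forms
\begin{equation}\label{pair}
\phi_t=\phi_0+O(t),\qquad\psi_t=\psi_0+O(t),
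\end{equation}
for instance those given by Lemma \ref{lift}. The Hodge star and the $L^2$ product are those of the rescaled form $\phi_t$. The norms are uniformly equivalent to a fixed $L^2$ norm on $N$, and all constants are independent of small $t$. The derivative of $\Theta$ at $\phi_t$ is $*J$, where $J=\frac43\pi_1+\pi_7-\pi_{27}$ \cite[Proposition 10.3.5]{Joyce}.

\subsection{The product model}\label{model}

Fix $y_0\in B$. Take coordinates $y$ on a neighbourhood $U$ of diameter $\rho$, orthonormal at $y_0$. If $y_0\in\partial B$, we arrange that $B=\{y_n\ge0\}$. Trivialise $N|_U=X\times U$, with coordinates $x$ on $X$. Up to an automorphism $1+O(t)$, we may assume that the horizontal distribution is the product one, and that $\vartheta$ is pulled back from $X$. Then
\[
d_t=d'+\kappa\wedge i_{\partial_\vartheta},\qquad d'=t^{-1}d_X+d_y .
\]
Embed $U$ in a fixed large flat torus. We regard $d'$ as the exterior derivative of $Y=X\times T^3$, with $X$ scaled by $t$. In (I) the third circle is the $\vartheta$ direction, on which nothing depends. The frozen form $\phi'=\phi_0(y_0)$ is a torsion free product structure on $Y$. Primes will refer to this model.

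For a section $w$ of $V\oplus W$, the rescaled Lie derivative is $L_w=d_ti_w+i_wd_t$. In the chart put
\[
\bD w=(w,\ t^{-1}w^V,\ t^{-1}\partial_xw,\ \partial_yw).
\]
A finite cover defines a norm $\norm{\bD w}$, independent of choices up to uniform equivalence. Since $X$ has no parallel vector fields, $\norm{\bD w}$ is equivalent in the model to $\norm w+\norm{\nabla'w}$. A sequence bounded in this norm, with $t\to0$, subconverges in $L^2$ to a section of $W$ which is constant along the fibres. Expanding $L_w$ gives
\begin{equation}\label{Lie}
|L_w\alpha|\le C|\bD w|(|\alpha|+|\partial_x\alpha|)+C|w||\partial_y\alpha| .
\end{equation}
In particular, over $U$ and with $C$ independent of $\rho$,
\begin{equation}\label{freeze}
\norm{L_w\phi_t-L'_w\phi'}\le C(\rho+t)\norm{\bD w}+C\norm w .
\end{equation}

We need two standard facts about the closed manifold $Y$ (\emph{cf.} \cite{Hitchin}, \cite[section 2]{DonaldsonBVP}). First, the Bochner formula and Ricci flatness give
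\begin{equation}\label{bochner}
\norm{\nabla'w}\le\norm{L'_wg'}\le C\norm{L'_w\phi'} .
\end{equation}
Second, every exact 3-form $\beta$ splits orthogonally as
\begin{equation}\label{split}
\beta=\sigma+L'_v\phi',\qquad J'\sigma=-\sigma,\qquad-\langle J'\beta,\beta\rangle'=\norm\sigma^2 .
\end{equation}
Indeed, if $\sigma$ is exact and orthogonal to all $L'_w\phi'$, then $d^*\sigma$ has type $14$. So $\sigma=d\eta$, where $\eta=\Delta^{-1}d^*\sigma$ is coclosed of type $14$. Differentiating $\eta\wedge*\phi'=0$ and $\eta\wedge\phi'=\pm*\eta$ shows that $\sigma$ has type $27$. The last formula holds because $*J'L'_v\phi'=L'_v(*\phi')$ is exact.

\subsection{Weighted maximal submanifold system}

Here $J$ and $*$ refer to $\phi_0$. At each point of $B$, an element of $\cC^3$ near $\phi_0$ can be written as $\theta^{123}-\sum\theta^i[\omega_i]$ with $[\omega_i]\cdot[\omega_j]=m\delta_{ij}$, uniquely up to $SO(3)$. We assign to it the element $\frac m2\mu-\sum\theta^{jk}[\omega_i]$ of $\cC^4$. The derivative of this map is $*J$. For variations of the $\theta^i$, and variations of the $\omega_i$ within their span, this is the pointwise formula for $\Theta$. For anti-self-dual variations $\alpha_i$ it holds because $\theta^i\wedge\alpha_i$ has type $27$. In particular $J$ preserves $\cC^3$.

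\begin{lem}\label{limit}
Let $a$ lie in the $L^2$ completion of $\cC^3$, and put $b=*Ja$. Suppose that
\begin{itemize}
\item[(i)] $\int a\wedge z=0$ for every closed $z\in\cC^4$;
\item[(ii)] $\int b\wedge z=0$ for every closed $z\in\cC^3$ in setting (I), or for every $z\in d_0\cC^2_c$ in setting (II).
\end{itemize}
Then $a=d_0i_w\phi_0$ for a unique $w\in H^1_0(B,W)$.
\end{lem}

\begin{proof}
By Hodge theory with boundary \cite{Schwarz}, an $L^2$ 1-form with values in a flat bundle which annihilates all closed $(n-1)$-forms is $du$, with $u\in H^1_0$. Dots over letters denote the variations defined by $a$.

In (II), write $a=\dot\lambda-\dot\xi$, where $\lambda=\theta^{123}$. Condition (i) gives $\int\dot\lambda=0$ and $\dot\xi=du$ with $u\in H^1_0$. Condition (ii) shows that $\dot m$ is constant. The volume form of $\xi\cdot\xi$ is $m^{3/2}\lambda$, and its integral is stationary by (\ref{wms}). Hence $\dot m=0$. So $a$ and $b$ are the variations of (\ref{classes}) under $\dot\xi=du$.

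In (I), every element of $\Omega^2(B,\cH^2)$ is closed, so (i) shows that the coefficient $p$ of $\vartheta$ does not vary. As $p\cdot p=m/h$, the elements $a$ and $b$ are the variations of (\ref{classes}) under some $\dot h$, some $\dot\xi\perp p$, and a change $\dot\vartheta=c$ by a 1-form on $B$. We use three families of test forms.
\begin{itemize}
\item In (i), take $z=\vartheta\wedge\zeta p$ with $\zeta$ a closed 1-form. This gives $c=df$ with $f\in H^1_0$.
\item In (ii), take closed $z\in\Omega^1(B,\cH^2)$. This gives $\dot\xi=du$ with $u\in H^1_0$, and then $u\perp p$.
\item In (ii), take $z=\vartheta\wedge\tau-\zeta$, where $\tau$ is any 2-form and $d\zeta=e\tau$. Such $\zeta$ exists since $H^2(B,\cH^2)=0$. This gives $\int(\frac12\dot h-e\cdot u)\tau=0$, so $\dot h=2e\cdot u$.
\end{itemize}

In both settings $a$ and $b$ are weakly closed, so $u$ weakly solves the linearisation of (\ref{wms}). Tangential fields solve it by diffeomorphism invariance, hence so does the normal part $u^\perp\in H^1_0$. Equation (\ref{wms}) is the Euler-Lagrange equation of $\int h^{1/2}\vol$, and says that the second fundamental form of $H$ has trace $\operatorname{tr}\II=h^{-1}e^\perp$. The second variation \cite[section 2.4]{Li}, computed in the same way for $n=2$ and $n=3$, therefore gives
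\[
0=\int_Bh^{1/2}\left(\nabla^\perp u^\perp\cdot\nabla^\perp u^\perp-|u^\perp\cdot\II|^2-2h^{-2}(e\cdot u^\perp)^2\right)\vol .
\]
The normal bundle, taken inside $p^\perp$ in (I), is negative definite. So $u^\perp$ is parallel, and vanishes by the boundary condition.

Finally, $d_0i_w\phi_0$ is the Lie derivative of $\phi_0$ along $w=w^B+f\partial_\vartheta$. It corresponds to $u=\xi(w^B)$ and $c=df$. This gives the existence of $w$. If $a=0$ then $du=0$ and $df=0$, which gives uniqueness.
\end{proof}

\subsection{Gauge fixing}

Write $H^1_0$ for the sections of $V\oplus W$ of class $H^1$ which vanish on $\partial N$.

\begin{lem}\label{korn}
For $w\in H^1_0$ we have $\norm{\bD w}\le C\norm{L_w\phi_t}$.
\end{lem}

\begin{proof}
A partition of unity on $B$, with (\ref{freeze}) and (\ref{bochner}), gives $\norm{\bD w}\le C(\norm{L_w\phi_t}+\norm w)$. If the lemma fails, there are $t_j\to0$ and $w_j$ with $\norm{w_j}=1$ and $d_{t_j}i_{w_j}\phi_{t_j}\to0$. A subsequence converges in $L^2$ to some nonzero $w\in H^1_0(B,W)$. Testing against $\iota_{t_j}z$, for $z\in\cC^4_c$, gives $d_0i_w\phi_0=0$. This contradicts the uniqueness in Lemma \ref{limit}.
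\end{proof}

Let $\cZ$ be the $L^2$ closure of $d_t\Omega^2_c$. Its elements remain closed when extended by zero across the boundary. By Lemma \ref{korn}, $\cG=\{L_w\phi_t:w\in H^1_0\}$ is a closed subspace of $\cZ$. Our \textbf{gauge slice} $\cS$ is the orthogonal complement of $\cG$ in $\cZ$. We write $P_\cZ,P_\cG,P_\cS$ for the orthogonal projections.

For $\gamma\in\cZ$, naturality of $\Theta$ and closedness of $\psi_t$ give
\[
\langle J\gamma,L_w\phi_t\rangle=\int\gamma\wedge L_w\Theta(\phi_t)=\int\gamma\wedge L_w(\Theta(\phi_t)-\psi_t).
\]
By (\ref{Lie}) and Lemma \ref{korn}, it follows that
\begin{equation}\label{almost}
\norm{P_\cG J\gamma}\le Ct\norm\gamma\qquad\text{for }\gamma\in\cZ .
\end{equation}

\subsection{Uniform estimates I: weakly null sequences}

\begin{lem}\label{null}
Suppose $t_j\to0$, and $\gamma_j\in\cS$ have norm one and converge weakly to zero in $L^2(N)$. Then $\liminf\,(-\langle J\gamma_j,\gamma_j\rangle)>0$.
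\end{lem}

\begin{proof}
We show that each $y_0\in B$ has a neighbourhood $U$ and a constant $c>0$ such that, for every smooth $\chi$ supported in $U$, the forms $\beta_j=\chi\gamma_j$ satisfy
\begin{equation}\label{local}
-\langle J\beta_j,\beta_j\rangle\ge c\norm{\beta_j}^2-o(1).
\end{equation}
The lemma follows by summing over a partition with $\sum\chi^2=1$. Below, $C$ is independent of the diameter $\rho$ of $U$.

\emph{Step 1: decomposition in the model.} Extend $\beta_j$ by zero to $Y$. The forms $d'\beta_j=d\chi\wedge\gamma_j-\kappa\wedge i_{\partial_\vartheta}\beta_j$ are bounded and weakly null. The Laplacian of $Y$ is $t^{-2}\Delta_X+\Delta_{T^3}$. Its inverse square root has norm at most $Ct$ on the complement of $\ker\Delta_X$, and is a fixed compact operator on $\ker\Delta_X$. Hence the coexact part of $\beta_j$ tends to zero in $L^2$. So does the harmonic part, which lies in a fixed finite dimensional space. By (\ref{split}),
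\[
\beta_j=\sigma_j+L'_{v_j}\phi'+o(1),\qquad-\langle J'\beta_j,\beta_j\rangle'=\norm{\sigma_j}^2+o(1).
\]
Take $v_j$ orthogonal to the parallel fields, so that $\norm{\bD v_j}\le C\norm{\beta_j}$.

We claim that $v_j\to0$ in $L^2$. Any subsequential limit $v$ is fibrewise constant. For smooth fibrewise constant $w$, the form $L'_w\phi'$ is fibrewise parallel and independent of $t$, and
\[
\langle L'_v\phi',L'_w\phi'\rangle'=\lim\langle L'_{v_j}\phi',L'_w\phi'\rangle'=\lim\langle\beta_j,L'_w\phi'\rangle'=0 .
\]
So $v$ is parallel, hence zero.

\emph{Step 2: the boundary condition.} If $y_0$ is interior, put $\hat v_j=0$. Otherwise $\beta_j=0$ on the slab $\{-1<y_n<0\}$, so there $\norm{L'_{v_j}\phi'}\le\norm{\sigma_j}+o(1)$. We use Nitsche's reflection \cite{Nitsche}. Identify vectors with 1-forms, and on $\{0<y_n<\frac12\}$ put
\[
\hat v_j=3R_1^*v_j-2R_2^*v_j,\qquad R_k:y_n\mapsto-ky_n .
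\]
Then $\hat v_j$ and $v_j$ have the same trace on $\{y_n=0\}$. The maps $R_k$ are affine, so $L'_{\hat v_j}g'$ is the same combination of pullbacks of $L'_{v_j}g'$. Apply (\ref{bochner}) to a cutoff of the field which equals $v_j$ for $y_n<0$ and $\hat v_j$ for $y_n>0$. As $v_j\to0$, we obtain
\[
\norm{\bD\hat v_j}_{L^2(U)}\le C\norm{\sigma_j}+o(1).
\]
The field $w_j=v_j-\hat v_j$ vanishes on the boundary. Over $U$ it satisfies $\norm{w_j}\to0$ and $\norm{\bD w_j}\le C\norm{\beta_j}+o(1)$.

\emph{Step 3: the gauge condition.} Since $\chi w_j\in H^1_0$ and $\gamma_j\in\cS$,
\[
0=\langle\gamma_j,L_{\chi w_j}\phi_{t_j}\rangle=\langle\beta_j,L_{w_j}\phi_{t_j}\rangle+o(1).
\]
By (\ref{freeze}), this gives $|\langle\beta_j,L'_{w_j}\phi'\rangle'|\le C\rho\norm{\beta_j}^2+o(1)$. Now pair $\beta_j$ with its decomposition, writing $v_j=\hat v_j+w_j$:
\[
\norm{\beta_j}^2\le C\norm{\beta_j}\norm{\sigma_j}+C\rho\norm{\beta_j}^2+o(1).
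\]
For small $\rho$ we conclude that $\norm{\sigma_j}^2\ge C^{-1}\norm{\beta_j}^2-o(1)$. The quadratic forms of $J$ and $J'$ differ by at most $C(\rho+t)$ over $U$. Decreasing $\rho$ again, we get (\ref{local}).
\end{proof}

\subsection{Uniform estimates II: the $L^2$ bound}

\begin{prop}\label{L2}
There are finitely many smooth $d_t$-closed 3-forms $z_t^1,\ldots,z_t^l$, each $O(1)$, such that for small $t$ and all $\gamma\in\cS$,
\[
\norm\gamma\le C\Big(\norm{P_\cZ J\gamma}+\sum_i|\langle J\gamma,z_t^i\rangle|\Big).
\]
In setting (II) one can take $l=0$.
\end{prop}

\begin{proof}
In (I), choose a sequence $z^i$ which is $L^2$-dense among the closed elements of $\cC^3$, with closed lifts $z^i_t$ as in Lemma \ref{lift}. If no finite part of the sequence works, there are $t_j\to0$ and unit vectors $\gamma_j\in\cS$ such that $P_\cZ J\gamma_j\to0$ and $\langle J\gamma_j,z^i_{t_j}\rangle\to0$ for every $i$. In (II) we argue likewise without the $z^i$. Pass to a weak limit $a$. By Lemma \ref{null}, $a\ne0$.

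We first show that $a$ is fibrewise harmonic. For fixed smooth $\eta$ and $w$ with compact support,
\[
td_t\eta\to d_f\eta,\qquad tL_w\phi_t\to d_fi_w\phi_0 .
\]
Hence $d_fa=0$, $d_f*Ja=0$, and $a$ is orthogonal to all $d_fi_w\phi_0$. On almost every fibre, view $a$ as a $T^3$-invariant form on $X\times T^3$. By (\ref{split}), its exact part $\sigma$ satisfies $J\sigma=-\sigma$. Thus $0=\langle Ja,\sigma\rangle=-\norm\sigma^2$, as claimed.

Testing $\gamma_j$ against closed lifts gives condition (i) of Lemma \ref{limit}. Testing $J\gamma_j$ against the $z^i_{t_j}$ in (I), or against $d_{t_j}\iota_{t_j}\eta$ with $\eta\in\cC^2_c$ in (II), gives condition (ii). So $a=d_0i_w\phi_0$ for some $w\in H^1_0(B,W)$.

On the other hand, for $w'\in C^\infty_c(B,W)$ the operator $i_{w'}$ anticommutes with $d_f$. So $L_{w'}\phi_t$ converges to $(Di_{w'}+i_{w'}D)\phi_0$, whose harmonic part is $d_0i_{w'}\phi_0$. The gauge condition makes $a$ orthogonal to all these forms. By density $a=0$, a contradiction.
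\end{proof}

We record a version without the gauge condition. For $\gamma\in\cZ$ and $v\in H^1_0$,
\begin{equation}\label{apriori}
\norm\gamma+\norm{\bD v}\le C\Big(\norm{P_\cZ(J\gamma+L_v\phi_t)}+\norm{P_\cG\gamma}+\sum_i|\langle J\gamma,z^i_t\rangle|\Big).
\end{equation}
Indeed, by (\ref{almost}), $\norm{L_v\phi_t}$ is at most the first term on the right plus $Ct\norm\gamma$. Now apply Proposition \ref{L2} to $P_\cS\gamma$, and use Lemma \ref{korn}.

\subsection{Uniform estimates III: higher derivatives}

Fix a finite set $\cV$ of vector fields on $N$ which project to vector fields on $B$, are tangent to $\partial N$, and generate all vector fields tangent to $\partial N$. In a boundary chart they generate $\partial_x$, $\partial_{y_1},\ldots,\partial_{y_{n-1}}$ and $y_n\partial_{y_n}$. Lift them to $M$ using $\vartheta$.

The flow of $Z\in\cV$ does not raise weights. Its action on rescaled forms, and on the norm $\norm{\bD w}$, is therefore uniformly bounded for bounded time. It commutes with $d_t$, and preserves $\cZ$ and $H^1_0$. Its generator $\cL_Z$ is differentiation along $Z$, plus an algebraic term which is $O(1)$.

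Fix also a vector field $Z_0$ transverse to the boundary. Let $\norm u_k$ be the sum of the $L^2$ norms of all derivatives of $u$ of order at most $k$ along $\cV\cup\{tZ_0\}$. These are conormal Sobolev norms of the kind used for boundary layers (\emph{cf.} \cite{MR}). Over compact subsets of the interior they control the $H^k$ norms uniformly.

\begin{prop}\label{inverse}
For small $t$ there is a linear map $f\mapsto(\Gamma,v)$, from $L^2$ 3-forms to $(\cS+\operatorname{span}z^i_t)\times H^1_0$, such that
\[
J\Gamma+L_v\phi_t-f\perp\cZ,\qquad\norm\Gamma_k\le C_k\norm f_k\quad\text{for all }k .
\]
\end{prop}

\begin{proof}
Consider the map $\cS\oplus\R^l\to\cS$ sending $(\gamma,c)$ to $P_\cS J(\gamma+\sum c_iz^i_t)$. By Proposition \ref{L2} and (\ref{almost}), its adjoint is uniformly bounded below. So it has a uniformly bounded right inverse, which we apply to $P_\cS f$ to define $\Gamma=\gamma+\sum c_iz_t^i$. Define $v$ by $L_v\phi_t=P_\cG(f-J\Gamma)$. This proves the case $k=0$. We absorb $\sum c_iJz^i_t$ into $f$, and estimate $\gamma$.

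\emph{Conormal derivatives.} The equations are
\[
\int*(J\gamma+L_v\phi_t-f)\wedge z=0\quad(z\in\cZ),\qquad\int*\gamma\wedge L_w\phi_t=0\quad(w\in H^1_0).
\]
Both spaces of test objects are preserved by the flows of $\cV$. So we may apply a product $\cL^I$ of $k$ Lie derivatives to the remaining factors, using the Leibniz rule. Derivatives of the coefficients are $O(1)$, and the terms $L_w(\cL^{I'}\phi_t)$ are controlled by (\ref{Lie}) and Lemma \ref{korn}. Hence
\[
\norm{P_\cZ(J\cL^I\gamma+L_{\cL^Iv}\phi_t)}+\norm{P_\cG\cL^I\gamma}
\le C\norm f_k+C\sum_{|I'|<k}\big(\norm{\cL^{I'}\gamma}+\norm{\bD\cL^{I'}v}\big).
\]
Integration by parts bounds $\langle J\cL^I\gamma,z^i_t\rangle$ by $C\norm\gamma$. By (\ref{apriori}) and induction, all derivatives of $\gamma$ and $\bD v$ of order at most $k$ along $\cV$ are bounded by $C_k\norm f_k$. Their existence follows from the same argument, with the last derivative replaced by a difference quotient along the flow.

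\emph{Normal derivatives.} Work in a boundary chart. Call an expression \emph{tangential} if it is a linear combination, with $O(1)$ coefficients, of $\gamma$, $\bD v$, $f$, their first derivatives along $\cV$, and $t\partial_{y_n}f$. Every component of $t\partial_{y_n}\bD v$ is tangential, except $u=t\partial_{y_n}^2v$. Multiply by $t$ the equations
\[
d_t\gamma=0,\qquad i_w\phi_t\wedge d_t*\gamma=0\ \text{ for all }w,\qquad d_t*(J\gamma+L_v\phi_t-f)=0 .
\]
With $\nu=dy_n$ and $\dot\gamma=t\partial_{y_n}\gamma$, we find that
\begin{equation}\label{symbol}
\nu\wedge\dot\gamma,\qquad\langle\dot\gamma,\nu\wedge i_w\phi_t\rangle,\qquad i_\nu(J\dot\gamma+\nu\wedge i_u\phi_t)
\end{equation}
are tangential.

These expressions determine $(\dot\gamma,u)$ algebraically. To see this, suppose they vanish. The first two give $\dot\gamma=\nu\wedge\eta$, where $i_\nu\eta=0$ and $\eta$ has type $14$. Then $\dot\gamma\wedge\phi_t=0$ and $\dot\gamma\wedge*\phi_t=0$, so $J\dot\gamma=-\dot\gamma$. The third now gives $\dot\gamma=\nu\wedge i_u\phi_t$. By the second, $\dot\gamma=0$, and hence $u=0$.

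Thus $t\partial_{y_n}(\gamma,\bD v)$ is tangential. Differentiating this identity, and inducting on the number of normal derivatives, completes the proof.
\end{proof}

\section{Genuine $G_2$ solutions}

\begin{prop}\label{perturb}
For any closed forms as in (\ref{pair}) and all small $t$, there is a torsion free structure $\phi_t+\Gamma_t$, smooth in the interior and $C^1$ up to the boundary. For each $k\ge8$ and $t<t_k$,
\[
\norm{\Gamma_t}_k\le C_k\norm{\Theta(\phi_t)-\psi_t}_k .
\]
\end{prop}

\begin{proof}
Stretch the normal variable by $t^{-1}$ near the boundary. As $\dim N\le7$, Sobolev embedding gives
\begin{equation}\label{sobolev}
\sup|u|\le Ct^{-1/2}\norm u_4 .
\end{equation}
Write $*\Theta(\phi_t+\Gamma)=\phi_t+J\Gamma+Q(\Gamma)$, where $Q$ is a smooth fibre map vanishing to second order. For $k\ge8$, on the ball $\norm\Gamma_k\le t^{3/4}$, the Leibniz rule and (\ref{sobolev}) give
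\[
\norm{Q(\Gamma)-Q(\Gamma')}_k\le C_kt^{-1/2}(\norm\Gamma_k+\norm{\Gamma'}_k)\norm{\Gamma-\Gamma'}_k .
\]
Apply Proposition \ref{inverse} to $f=*\psi_t-\phi_t-Q(\Gamma)$. Since $*\psi_t-\phi_t=O(t)$, this defines a contraction of the ball for $t<t_k$. Its fixed point $\Gamma$ satisfies the stated bound, and is independent of $k$ by uniqueness in the ball for $k=8$.

Put $\tilde\phi=\phi_t+\Gamma$, a closed $G_2$-structure. As $*\psi_t\perp\cZ$, we have solved
\[
*\Theta(\tilde\phi)+L_v\phi_t\perp\cZ .
\]
We show that $v=0$, using diffeomorphism invariance in the spirit of Joyce's argument \cite[section 10.3]{Joyce}. The form $L_v\tilde\phi$ lies in $\cZ$, and
\[
\int\Theta(\tilde\phi)\wedge L_v\tilde\phi=3\int L_v\vol_{\tilde\phi}=0 .
\]
Hence $\langle L_v\phi_t,L_v\tilde\phi\rangle=0$, and so $\norm{L_v\phi_t}\le\norm{L_v\Gamma}$. We estimate the right side by (\ref{Lie}). For the term $|v||\partial_{y_n}\Gamma|$ we use Hardy's inequality $\norm{v/y_n}\le C\norm{\bD v}$. This gives
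\[
\norm{L_v\Gamma}\le C\norm{\bD v}\sup\Big(|\Gamma|+\sum_{Z\in\cV}|\cL_Z\Gamma|\Big)\le Ct^{1/2}\norm{\bD v}.
\]
By Lemma \ref{korn}, $v=0$. Therefore $d_t\Theta(\tilde\phi)=0$.

The structure is $C^1$ up to the boundary by Sobolev embedding. The two closedness equations and the gauge condition form a first order system for the $\cS$-component of $\Gamma$. At $\Gamma=0$ its symbol is (\ref{symbol}) with $u=0$, which is injective for every $\nu\ne0$. The symbol stays injective for small $\Gamma$, so elliptic regularity gives smoothness in the interior.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in settings (I) and (II)]
Apply Proposition \ref{perturb} to the closed lifts of $\phi_0$ and $\psi_0$. Then $\norm{\Gamma_t}_k\le C_kt$. This gives the interior estimate, and (\ref{sobolev}) gives the uniform one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asymptotic}]
By Borel's lemma there is a family $\phi_t^\flat$ asymptotic to $\hat\phi$. The exact forms $d\delta_t\phi^\flat_t$ and $d\delta_t\Theta(\phi^\flat_t)$ are $O(t^m)$ for all $m$. Hodge theory for a fixed invariant metric on $M$ \cite{Schwarz} gives invariant primitives with the same property. We subtract them, noting that $\delta_t^{-1}$ costs only a fixed power of $t$. This produces closed forms as in (\ref{pair}), with $\phi_t$ asymptotic to $\hat\phi$, and $\Theta(\phi_t)-\psi_t=O(t^m)$ for all $m$. By Proposition \ref{perturb}, $\norm{\Gamma_t}_k$ decays faster than any power of $t$. So does each $C^k$ norm on $N$, since passing to it costs at most $t^{-k-1/2}$.
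\end{proof}

\begin{rmk}
In (II) we have $\Gamma_t\in\cZ$. The solution thus has the same boundary value and relative cohomology class as $\phi_t$, and solves the boundary value problem of \cite{DonaldsonBVP}. In (I) the forms $z^i_t$ allow finitely many adjustments to these data.
\end{rmk}

\section{$Spin(7)$ analogues}

We now prove Theorem \ref{main} in setting (III), using Joyce's formulation in terms of anti-self-dual forms \cite[sections 10.5, 13.6]{Joyce}. Deforming $\Phi_0$ by traceless symmetric endomorphisms sweeps out a submanifold of $Spin(7)$ forms with tangent space $\Lambda^4_-$. Hence there is a smooth fibre map $F:\Lambda^4_-\to\Lambda^4_+$, defined near zero and vanishing there to second order, such that every $\Phi_0+\eta+F(\eta)$ is a $Spin(7)$ form.

Lemma \ref{lift} gives a closed form $\Phi_0+E_t$ with $E_t=O(t)$. Attach a collar to $B$ to obtain $N^+\to B^+$. Extend the circle bundle, the $Spin(7)$ form $\Phi_0$ and the error $E_t=O(t)$ smoothly; no equation is required on the collar. Take a cutoff $\chi$ on $B^+$, equal to one on $B$, with compact support in the interior. Let $K\subset N^+$ be the preimage of its support.

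\begin{lem}\label{beurling}
There is a linear map $R_t$, from self-dual $L^2$ forms to $d_t$-closed $L^2$ forms on $N^+$, with $(R_tf)^+=f$. For $f$ supported in $K$,
\[
\norm{R_tf}_{H^k(K)}\le C_k\norm f_{H^k},
\]
with $C_k$ independent of $t$.
\end{lem}

\begin{proof}
Let $\cZ$ now be the closure of $d_t\Omega^3_c$. For $\alpha\in\cZ$ we have $\int\alpha\wedge\alpha=0$, so $\norm{\alpha^+}=\norm{\alpha^-}$. The self-dual parts therefore form a closed subspace. Write $f=\alpha^++\sigma$, with $\alpha\in\cZ$ and $\sigma$ orthogonal to that subspace. Since $\sigma$ is self-dual and coclosed, it is closed. Put $R_tf=\alpha+\sigma$. Then $\norm{R_tf}\le\sqrt2\norm f$.

For fixed $t$, the operator $d_t$ has injective symbol on anti-self-dual forms, so $R_tf$ is locally as regular as $f$. To get uniform bounds, let $\alpha$ be closed, and let $Z$ be a vector field on $N^+$ which projects to $B^+$. Then $\beta=\cL_Z\alpha$ equals $d_ti_{Z_t}\alpha$, where the rescaled field $Z_t=tZ^V+Z^B$ is bounded. For a cutoff $\zeta$ pulled back from the base, Stokes' theorem gives
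\[
\Big|\int\zeta^2\beta\wedge\beta\Big|\le C\norm{\zeta\beta}\norm\alpha_{L^2(\operatorname{supp}\zeta)} .
\]
Also $\norm{\zeta\beta}^2=2\norm{\zeta\beta^+}^2-\int\zeta^2\beta\wedge\beta$, and $|\beta^+-\cL_Z(\alpha^+)|\le C|\alpha|$. Hence
\[
\norm{\zeta\cL_Z\alpha}\le C\norm{\zeta\cL_Z(\alpha^+)}+C\norm\alpha_{L^2(\operatorname{supp}\zeta)} .
\]
The form $\cL_Z\alpha$ is again closed, and such fields $Z$ span the tangent spaces. Induction with nested cutoffs proves the lemma.
\end{proof}

For self-dual $f$ supported in $K$, consider the equation
\[
f=\chi\left\{F\big((E_t+R_tf)^-\big)-E_t^+\right\}.
\]
For $k\ge5$, the space $H^k(K)$ is an algebra contained in $C^1$. By Lemma \ref{beurling}, the right side is a contraction of the ball of radius $t^{1/2}$ when $t<t_k$. The fixed point is independent of $k$, and is $O(t)$. Over $B$, put $\eta=(E_t+R_tf)^-$. Then
\[
\varphi_t=\Phi_0+E_t+R_tf=\Phi_0+\eta+F(\eta)
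\]
is a closed $Spin(7)$ form, hence torsion free, and $\varphi_t=\Phi_0+O(t)$. Finally, the equation $d_tR_tf=0$ is a quasilinear system with injective symbol for $(R_tf)^-$ on the interior of $N^+$. So $\varphi_t$ is smooth up to $\partial M$. This completes the proof of Theorem \ref{main}.

\section{Geometric aspects}

\subsection{Coassociative fibres}

\begin{prop}
In setting (II), for small $t$, the fibres over any compact subset of the interior of $B$ perturb to a fibration by coassociative K3 surfaces.
\end{prop}

\begin{proof}
This is McLean's argument \cite{McLean} with parameters. In a chart put $y=y_0+ts$. On $X\times\{|s|\le2\}$, the forms $t^{-3}\delta_t\varphi_t$ converge smoothly to the product structure, uniformly in $y_0$. Restrict them to the graph of $s_0+\nu$, where $|s_0|\le1$ and $\nu\in C^{1,\alpha}(X,\R^3)$ has mean zero. The restriction is exact, as $H^3(X)=0$. In the limit its linearisation is $\nu\mapsto-d\sum\nu^i\omega_i$, an isomorphism onto the exact 3-forms. The implicit function theorem gives a unique small coassociative graph for each $s_0$. Both $\nu$ and $\partial_{s_0}\nu$ tend to zero with $t$, so these graphs foliate. By uniqueness, the foliations agree on overlaps.
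\end{proof}

\subsection{Holonomy}

\begin{prop}\label{holonomy}
In (I) and (III), assume $e\ne0$. Suppose that at some interior point there is no nonzero tangent vector $u$ for which $\II(u,\cdot)$ takes values in $\R e^\perp$. Then for small $t$ the metrics of Theorem \ref{main} have restricted holonomy exactly $G_2$ in (I) and (II), and exactly $Spin(7)$ in (III).
\end{prop}

\begin{proof}
Restrict to a small ball around the point. The fundamental group is then finite, and we pass to the universal cover. Suppose the holonomy is smaller along a sequence $t\to0$. By the classification of Ricci flat holonomy groups \cite[chapters 3, 10]{Joyce}, there is a unit parallel form $T_t$, which is either a 1-form or, in (III), a section of $\Lambda^2_7$.

The generator of the circle action has covariant derivative of size $O(t^2)$. It acts on parallel forms with integer weights, so these weights vanish and $T_t$ is invariant. By the Koszul formula, in rescaled frames the Levi-Civita connection is $t^{-1}\nabla^X+\partial_y+O(1)$. Hence a subsequence of $T_t$ converges uniformly to a nowhere zero, fibrewise parallel form $T$. By Lemma \ref{lift}, limits of closed forms are weakly $d_0$-closed.

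If $T$ is a 1-form, it is dual to a section $u$ of $W$. The equation $d_0T=0$ and the hypothesis on $e$ show that $u$ has no $\vartheta$ component. The contractions of $u$ with the forms in (\ref{classes}) are also limits of parallel forms, so they are $d_0$-closed. This gives $d(\xi(u))=0$, and hence $\II(u,\cdot)=0$.

Otherwise $T=h^{-1/2}\vartheta\wedge u^\flat\pm(i_u\vol-h^{1/2}\xi(u))$ for a nowhere zero vector field $u$ on $B$. Then $d_0T=0$ gives $d(h^{1/2}\xi(u))=\pm h^{-1/2}e\,u^\flat$. So $\II(u,\cdot)$ takes values in $\R e^\perp$. Both cases contradict the hypothesis.
\end{proof}

\begin{rmk}
The hypothesis of Proposition \ref{holonomy} can be met in all three settings. By the Cauchy-Kovalevskaya theorem, any spacelike 2-jet with $\operatorname{tr}\II=h^{-1}e^\perp$ extends to a local solution of (\ref{wms}). Choose a tangent space avoiding excess $(-2)$-classes. Take the traceless part of $\II$ to be $A\otimes\nu$, where $A$ is invertible and $\nu$ is a normal vector outside $\R e^\perp$.
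\end{rmk}

\subsection{Open questions}

\begin{itemize}
\item Can one allow Lefschetz singularities and walls? This is the step needed for compact examples. The $L^2$ part of Lemma \ref{beurling} uses no geometry, but our higher estimates use the smoothness of the fibration.
\item In setting (I), can the forms $z^i_t$ be dispensed with? Fixing the 3-form on the boundary prescribes the normal derivative of $H$, and we do not know whether this problem is always nondegenerate.
\end{itemize}

\end{document}
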